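\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}

\title{Optimal Almost-Covering and\\ Khintchine's Theorem for Golden Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{golden system} is a group of isometries of a compact homogeneous manifold which also acts on a regular tree, and whose Hecke operator obeys the Ramanujan bound. The rotations of Lubotzky, Phillips and Sarnak and the Clifford+$T$ gates are the main examples.

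We prove that every golden system approximates almost every point as well as volume allows, with no logarithmic loss. More precisely:
\begin{itemize}
\item[(i)] The words of length $t$ equidistribute in $L^1$, and cover almost the whole manifold, on every scale at which the expected number of points tends to infinity.
\item[(ii)] For an \emph{arbitrary} approximation function, the number of approximations to almost every point is its expected value up to a square-root error, with logarithmic factors.
\item[(iii)] The Khintchine and Jarn\'ik dichotomies hold with the exact critical series, and no monotonicity is needed.
\end{itemize}
In particular we obtain the sharp Khintchine theorem for $\Z[1/p]$-points on $S^2$ and $S^3$, for every prime $p\equiv1\pmod 4$. This closes, for these spheres, the gap left by the theorems of Ghosh, Gorodnik and Nevo. We also find that the $T$-count of a random one-qubit unitary at precision $\varepsilon$ is $3\log_2(1/\varepsilon)+O(1)$, with exponential tails.

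The proofs expand each Hecke operator into Chebyshev polynomials. The leading terms are estimated in $L^2$, where different word lengths are almost orthogonal, and the remaining terms are estimated in $L^1$.
\end{abstract}

\section{Introduction}

A dense subgroup of a compact group supplies approximations to every element, and it is natural to compare the quality of an approximation with its cost. In number theory the cost is the denominator of a rational point. In quantum computation it is the number of expensive gates in a circuit. Volume gives the same obstruction in both settings: $N$ balls of measure $V$ cover a set of measure at most $NV$.

On the real line, this obstruction is the whole story for almost every point. Khintchine's theorem says that, for a monotone approximation function, almost every number has infinitely many approximations exactly when the total length of the relevant intervals is infinite. Schmidt \cite{Sch60} showed that the number of approximations is then asymptotic to its expected value. Lang \cite{Lan65} proposed extending such results to group varieties and homogeneous spaces.

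For spheres with \emph{all} denominators allowed, Kleinbock and Merrill \cite{KM15} proved a Khintchine theorem, and Alam and Ghosh \cite{AG22} proved a counting theorem. The problem changes when the denominators must be powers of one prime, since the approximating points are then much sparser. They form finitely many orbits of the free groups of rotations studied by Lubotzky, Phillips and Sarnak \cite{LPS86,LPS87}. Groups of the same kind underlie the golden gates of quantum computing \cite{Sar15,PS18}. This paper is about the following question.

\begin{center}
\emph{For these orbits, does volume alone decide how well almost every point is approximated?}
\end{center}

The answer was known to be yes on the level of exponents. Ghosh, Gorodnik and Nevo \cite{GGN13} determined the almost sure Diophantine exponent of the $\Z[1/p]$-points on $S^2$ and $S^3$. They went on to prove theorems of Khintchine and Jarn\'ik type for a large class of homogeneous varieties \cite{GGN14}, and counting theorems for algebraic groups \cite{GGN22}. Even under the Ramanujan bound, however, their divergence theorem needs the relevant series to diverge with an exponent strictly larger than the dimension. The convergence theorem uses the dimension itself, so the critical range is left open.

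There is a parallel gap for gates. Sarnak \cite{Sar15} and Parzanchevski and Sarnak \cite{PS18} proved that golden gates of length $t$ cover almost all of $PU(2)$ once the total volume of the balls is much larger than $t^2$. The volume bound only asks for it to be large. To our knowledge neither gap has been closed.

\subsection*{Current Techniques}

The works \cite{GGN13,GGN14,Sar15,PS18} bound the variance of the number of orbit points in a ball by an operator norm. On the $(q+1)$-regular tree, summation over the sphere of radius $t$ has norm of order $t\,q^{t/2}$. A count with mean $m$ therefore gets a variance bound of order $t^2m$. The factor $t$ in the norm is really present on the tree, and it is fatal in the critical range of Khintchine's theorem, where $m$ is about $1/t$.

The same factor appears in the study of finite Ramanujan graphs. It accounts for the $\log\log n$ window in the cutoff theorem of Lubetzky and Peres \cite{LP16} for the non-backtracking walk. Nestoridi and Sarnak \cite{NS23} removed it for graphs of logarithmic girth.

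Chebyshev polynomials of the first kind avoid the factor $t$. They were used in this way for the diameter bound in \cite{LPS88}, and recently by Altschuler \cite{Alt26} to show that balls in Ramanujan graphs grow at the optimal rate. The resulting operators have coefficients of both signs and involve words of many lengths. They show that some short word reaches a given point, but they do not count such words.

\subsection{Our Results and Techniques}

Throughout, $M$ is a compact connected Riemannian manifold of dimension $D\ge1$ whose isometry group is transitive. We write $d$ for its metric, $\Delta$ for its diameter and $\mu$ for its normalized volume. The measure of an open ball of radius $r$ is denoted $V(r)$.

\begin{definition}[Golden system]\label{def:golden}
Let $\Gamma$ be a group of isometries of $M$. Suppose that $\Gamma$ also acts on the $(q+1)$-regular tree, $q\ge2$, transitively on vertices and with finite vertex stabilizers. Fix a vertex $o$, let $|\gamma|$ be the distance from $o$ to $\gamma o$, and put
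\[
\Gamma_t=\{\gamma:|\gamma|=t\},\qquad
(A_tf)(x)=\frac1{|\Gamma_0|}\sum_{\gamma\in\Gamma_t}f(\gamma^{-1}x).
\]
We call $(\Gamma,M)$ a \emph{golden system} if $A_1$ has norm at most $2\sqrt q$ on the space $L^2_0(M)$ of functions with mean zero.
\end{definition}

Note that $|\Gamma_t|=|\Gamma_0|(q+1)q^{t-1}$ for $t\ge1$. Our first result concerns one word length at a time. Its bounds depend on the expected number of points and not otherwise on $t$.

\begin{theorem}[Covering at the volume bound]\label{thm:cover}
Let $(\Gamma,M)$ be a golden system, $B\subseteq M$ a measurable set and $t\ge1$. Suppose that $m=(q+1)q^{t-1}\mu(B)\ge1$. Then
\begin{itemize}
\item[(a)] $\displaystyle\int_M\left|\frac{\#\{\gamma\in\Gamma_t:x\in\gamma B\}}{|\Gamma_t|\,\mu(B)}-1\right|d\mu(x)\le\frac{10+\log_qm}{\sqrt m}$;
\item[(b)] $\displaystyle\mu\Big(M\setminus\bigcup_{|\gamma|=t}\gamma B\Big)\le\frac{(5+2\log_qm)^2}{m}$.
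\end{itemize}
Moreover, for all $t\ge0$ and all $B$ of positive measure,
\begin{itemize}
\item[(c)] $\displaystyle\mu\Big(M\setminus\bigcup_{|\gamma|\le t}\gamma B\Big)\le\frac4{q^t\mu(B)}$.
\end{itemize}
\end{theorem}

Part (b) replaces the bound $O(t^2/m)$ of \cite{PS18}. It tends to zero whenever $m\to\infty$, and by the volume bound the uncovered measure is close to $1$ when $m\to0$. Part (c) is the classical Chebyshev argument of \cite{LPS88,Alt26} carried over to $M$, and we claim no novelty for its proof.

Our second result treats all word lengths together. The radii are arbitrary, and even the centers may move.

\begin{theorem}[Counting approximations]\label{thm:count}
Let $(\Gamma,M)$ be a golden system. Let $y_1,y_2,\ldots\in M$ and $\psi(1),\psi(2),\ldots\in[0,\Delta]$ be arbitrary, and put
\[
N(x,T)=\sum_{t=1}^T\#\{\gamma\in\Gamma_t:d(x,\gamma y_t)<\psi(t)\},\qquad
\Psi(T)=\sum_{t=1}^T|\Gamma_t|\,V(\psi(t)).
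\]
For every $\eta>0$ and almost every $x\in M$,
\[
N(x,T)=\Psi(T)+O\Big((1+\Psi(T))^{1/2}\log^{5/2+\eta}(2+\Psi(T))\Big).
\]
The implied constant may depend on $x$, but not on $T$.
\end{theorem}

The error involves $\Psi(T)$ only, so the formula gives an asymptotic however slowly $\Psi$ diverges. The zero-one law follows at once.

\begin{corollary}[Khintchine and Jarn\'ik theorems]\label{cor:khintchine}
Let $(\Gamma,M)$ be a golden system, let $y\in M$, and let $\psi$ take values in $[0,\Delta]$. Let $W(\psi)$ be the set of $x$ such that $d(x,\gamma y)<\psi(|\gamma|)$ for infinitely many $\gamma\in\Gamma$. Then
\[
\mu(W(\psi))=\begin{cases}0&\text{if }\sum_tq^t\psi(t)^D<\infty,\\[2pt]1&\text{if }\sum_tq^t\psi(t)^D=\infty.\end{cases}
\]
If $\psi(t)\to0$ and $0<s<D$, then the $s$-dimensional Hausdorff measure of $W(\psi)$ is $0$ or $\infty$ according as $\sum_tq^t\psi(t)^s$ converges or diverges.
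\end{corollary}

The proofs use three ingredients. The first is a splitting of $A_t$ into a part that is small in $L^2$ and a part that is small in $L^1$. This is a real interpolation argument in the spirit of Bourgain \cite{Bou85}, and of the Lorentz space bounds on trees described by Cowling, Meda and Setti \cite{CMS98}. The second is an almost orthogonality estimate between different word lengths, obtained by smoothing at an intermediate scale as in Littlewood--Paley theory. The third is the dyadic method of Rademacher, Menshov and G\'al--Koksma, which was also used by Schmidt \cite{Sch60,Har98}.

\subsection{Rational Points and Quantum Gates}

We first state the arithmetic consequence. Distances on spheres are geodesic, and an integer vector is \emph{primitive} if its coordinates have no common factor.

\begin{corollary}[Denominators that are powers of a prime]\label{cor:spheres}
Let $p\equiv1\pmod4$ be prime, let $D\in\{2,3\}$, and let $\psi$ take values in $[0,\pi/2]$. For $x\in S^D$, let $N(x,K)$ be the number of primitive $v\in\Z^{D+1}$ such that, for some $1\le k\le K$,
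\[
\norm v=p^k\qquad\text{and}\qquad d(x,v/p^k)<\psi(k).
\]
Put $R_2(k)=6(p-1)p^{k-1}$, $R_3(k)=8(p+1)p^{2k-1}$ and $\Psi(K)=\sum_{k=1}^KR_D(k)V(\psi(k))$. Then, for every $\eta>0$ and almost every $x$,
\[
N(x,K)=\Psi(K)+O\Big((1+\Psi(K))^{1/2}\log^{5/2+\eta}(2+\Psi(K))\Big).
\]
In particular, almost every $x$ has finitely or infinitely many such approximations according as $\sum_kp^{(D-1)k}\psi(k)^D$ converges or diverges.
\end{corollary}

For example, for almost every $x\in S^2$ there are infinitely many rational points whose denominator $n$ is a power of $5$ and whose distance from $x$ is less than $(n\log n)^{-1/2}$. There are only finitely many if $\log n$ is replaced by $(\log n)^{1+\eta}$.

For gates, the quantity of interest is the least cost at a given precision. Fix $y\in M$, and for $0<\varepsilon\le\Delta$ define
\[
\tau_\varepsilon(x)=\min\{|\gamma|:d(x,\gamma y)<\varepsilon\},\qquad
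t_\varepsilon=\log_q\frac1{V(\varepsilon)}=D\log_q\frac1\varepsilon+O(1).
\]

\begin{corollary}[Gate counts]\label{cor:gates}
In a golden system, for all $0<\varepsilon\le\Delta$ and $s\ge0$,
\[
\mu\{x:|\tau_\varepsilon(x)-t_\varepsilon|>s\}\le(3|\Gamma_0|+4q)\,q^{-s}.
\]
For almost every $x$,
\[
\liminf_{\varepsilon\to0}\frac{\tau_\varepsilon(x)-t_\varepsilon}{\log_qt_\varepsilon}=-1
\qquad\text{and}\qquad
\limsup_{\varepsilon\to0}\frac{\tau_\varepsilon(x)-t_\varepsilon}{\log_qt_\varepsilon}\le1.
\]
In particular, over Clifford+$T$ the expected minimal $T$-count is $3\log_2(1/\varepsilon)+O(1)$ for a Haar random element of $PU(2)$, and $2\log_2(1/\varepsilon)+O(1)$ for a uniformly random pure state of one qubit.
\end{corollary}

\subsection*{Further Directions}

Our results leave the following questions open.
\begin{enumerate}
\item \emph{Several primes.} For $\Z[1/(p_1p_2)]$, many denominators have comparable size. The corresponding balls may have comparable radii, and Lemma~\ref{lem:orth} then gives nothing. The same difficulty arises for buildings of higher rank.
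\item \emph{The upper fluctuations.} We do not know the exact value of the $\limsup$ in Corollary~\ref{cor:gates}. Independent random points would give $0$.
\item \emph{Special targets and algorithms.} Our statements concern almost every point. They say nothing about a prescribed null set, such as the diagonal unitaries, and they do not find the approximating words efficiently.
\end{enumerate}

\section{Preliminaries}

We write $X\lesssim Y$ if $X\le CY$ for a constant $C$ depending only on $M$ and $q$, and $X\asymp Y$ if both $X\lesssim Y$ and $Y\lesssim X$. All functions are real. If an operator $P$ preserves $L^2_0(M)$, then $\norm P_0$ is its norm on that space. The next three facts are standard, and Appendix~\ref{app} contains their proofs.

\begin{fact}[Hecke relations]\label{fact:hecke}
The operators $A_t$ are self-adjoint, and $A_0$ is an orthogonal projection with $A_0A_t=A_tA_0=A_t$. Moreover
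\[
A_1^2=A_2+(q+1)A_0,\qquad A_1A_t=A_{t+1}+qA_{t-1}\quad(t\ge2).
\]
\end{fact}

Put $a_0=1$ and $a_t=(q+1)q^{t-1}$ for $t\ge1$. Then $A_t\one=a_t\one$, and $a_0+\dots+a_t\le3q^t$.

\begin{fact}[Volumes]\label{fact:vol}
We have $V(r)\asymp r^D$ for $0<r\le\Delta$, and $V(b)-V(a)\lesssim b^D-a^D$ for $0\le a\le b$. In particular $V$ is continuous and maps $[0,\Delta]$ onto $[0,1]$.
\end{fact}

\begin{fact}[Dyadic maximal inequality]\label{fact:max}
Let $Y_1,\dots,Y_L\in L^2(M)$ with $L\le2^\ell$, and let $w_1,\dots,w_L\ge0$. Suppose that $\norm{\sum_{i\in I}Y_i}_2^2\le\sum_{i\in I}w_i$ for every interval $I$. Then
\[
\Big\|\max_{k\le L}\Big|\sum_{i\le k}Y_i\Big|\Big\|_2^2\le(\ell+1)^2\sum_{i\le L}w_i .
\]
\end{fact}

The following published results are needed only for the corollaries. We write quaternions as $a+b\bi+c\bj+e\bk$, and the \emph{norm} of $\alpha$ is $\alpha\bar\alpha$. For a prime $p\equiv1\pmod4$, let $S_p$ be the set of the $p+1$ integer quaternions of norm $p$ with $a$ odd and positive and $b,c,e$ even. A word in $S_p$ is \emph{reduced} if no letter is followed by its conjugate.

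\begin{theorem}[\cite{LPS88}, see also \cite{DSV03}]\label{thm:factor}
Every integer quaternion $\alpha\equiv1\pmod2$ of norm $p^t$ can be written in exactly one way as $\pm p^rw$, where $r\ge0$ and $w$ is a reduced word in $S_p$ of length $t-2r$.
\end{theorem}

Hence reduced words are primitive, and the rotations $v\mapsto\alpha v\alpha^{-1}$ with $\alpha\in S_p$ generate a free group $\Gamma^{(p)}\le SO(3)$ of rank $(p+1)/2$. It acts on its Cayley tree, with $q=p$ and trivial stabilizers.

\begin{theorem}[\cite{LPS86,LPS87}]\label{thm:lps}
The pair $(\Gamma^{(p)},S^2)$ is a golden system.
\end{theorem}

\begin{theorem}[\cite{Sar15,PS18}]\label{thm:clifford}
The group generated by the Clifford+$T$ gates, acting on $PU(2)$ by left multiplication, is a golden system with $q=2$. Here $\Gamma_0$ is the Clifford group of order $24$, and $|\gamma|$ is the minimal $T$-count of $\gamma$.
\end{theorem}

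The spaces $L^2_0(S^2)$ and $L^2_0(SO(3))$ contain the same irreducible representations of $SO(3)\cong PU(2)$. Therefore each of the last two theorems holds on both $S^2$ and $SO(3)$.

\begin{theorem}[Mass transference \cite{BV06}]\label{thm:mtp}
Let $0<s<D$, and let $B(x_i,r_i)$ be balls in $M$ with $r_i\to0$. If $\limsup_iB(x_i,r_i^{s/D})$ has full measure, then $\limsup_iB(x_i,r_i)$ has infinite $s$-dimensional Hausdorff measure.
\end{theorem}

\section{Proof Strategy}

Let $f$ be the indicator of a ball of measure $V$, and let $g=f-V$. The number of orbit points that we want to count is a multiple of $A_tf$. The mean of $A_tf$ is $m\asymp q^tV$, and its deviation from the mean is $A_tg$.

\medskip\noindent\textbf{The Variance Argument:} The operator $A_t$ is a sum of about $t/2$ terms of the form $q^jF_{t-2j}$, up to bounded coefficients, where $F_s$ is a scaled Chebyshev polynomial in $A_1$. Each term sends $g$ to a function of $L^2$ norm $O(\sqrt m)$. Adding these bounds gives $\norm{A_tg}_2=O(t\sqrt m)$, which is the known estimate.

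\medskip\noindent\textbf{Our Approach:} The terms look alike in $L^2$, but not in $L^1$. The coefficients of $F_s$ have total absolute value $O(q^s)$, so the $j$th term has $L^1$ norm $O(q^{-j}m)$. We estimate the first $O(\log m)$ terms in $L^2$ and all the others in $L^1$. This gives Theorem~\ref{thm:cover}.

In the critical range of Theorem~\ref{thm:count} each mean $m_t$ is small, so no single length gives useful information. We therefore fix $j$ and sum over $t$ first. Take two lengths that are far apart. Since $m_t\asymp q^t\psi(t)^D$, either their means or their radii are very different. In the first case Cauchy--Schwarz makes their correlation small compared with the larger mean. In the second case the two balls live at different frequencies, which isometries do not mix. In both cases the correlation decays geometrically, and the sum over $t$ has variance $O(\Psi)$ for each fixed $j$.

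It remains to choose where to switch norms. We use $L^2$ for $O(\log\Psi)$ values of $j$, and the rest then has bounded $L^1$ norm. The switching point depends on the total mean $\Psi$ and not on the word length. This is why no power of $T$ appears in the error term.

\section{A Two-Norm Expansion of Hecke Operators}

In this section $(\Gamma,M)$ is a golden system. We first expand a single Hecke operator, and then compare the terms that come from different balls.

\subsection{The Expansion}

Let $\mathsf T_t$ be the Chebyshev polynomial defined by $\mathsf T_t(\cos\theta)=\cos t\theta$. Put
\[
F_0=A_0,\qquad F_t=2q^{t/2}\,\mathsf T_t\!\left(\frac{A_1}{2\sqrt q}\right)A_0\quad(t\ge1).
\]

\begin{lemma}\label{lem:expand}
For every $t\ge0$,
\begin{align}
A_t&=F_t+(q-1)\sum_{1\le j\le t/2}q^{j-1}F_{t-2j},\label{eq:AF}\\
F_t&=A_t-(q-1)\sum_{1\le j\le t/2}A_{t-2j}.\label{eq:FA}
\end{align}
Moreover $\norm{F_t}_0\le2q^{t/2}$ and $\norm{F_t}_{L^1\to L^1}\le2q^t$. For $t\ge1$ we have $F_t\one=(q^t+1)\one$.
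\end{lemma}

\begin{proof}
We compute with formal power series over the commutative algebra generated by $A_0$ and $A_1$, whose unit is $A_0$. Fact~\ref{fact:hecke} and the identity $1+2\sum_{t\ge1}\mathsf T_t(x)z^t=(1-z^2)/(1-2xz+z^2)$ give
\[
\sum_{t\ge0}A_tu^t=\frac{1-u^2}{1-A_1u+qu^2},\qquad
\sum_{t\ge0}F_tu^t=\frac{1-qu^2}{1-A_1u+qu^2}.
\]
Equations \eqref{eq:AF} and \eqref{eq:FA} follow from
\[
\frac{1-u^2}{1-qu^2}=1+(q-1)\sum_{j\ge1}q^{j-1}u^{2j},\qquad
\frac{1-qu^2}{1-u^2}=1-(q-1)\sum_{j\ge1}u^{2j}.
\]

The norm bounds are clear for $t=0$, so let $t\ge1$. On $L^2_0(M)$ the spectrum of $A_1/(2\sqrt q)$ lies in $[-1,1]$, where $|\mathsf T_t|\le1$. This gives $\norm{F_t}_0\le2q^{t/2}$. On constants $A_1$ acts as $q+1$, and $\mathsf T_t\big((z+z^{-1})/2\big)=(z^t+z^{-t})/2$ with $z=\sqrt q$ gives $F_t\one=(q^t+1)\one$.

Applying \eqref{eq:FA} to $\one$ now shows that $(q-1)\sum_{1\le j\le t/2}a_{t-2j}=a_t-q^t-1$. Each $A_s$ has norm at most $a_s$ on $L^1$. Hence, by \eqref{eq:FA} again,
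\[
\norm{F_t}_{L^1\to L^1}\le2a_t-q^t-1\le q^t+2q^{t-1}\le2q^t.\qedhere
\]
\end{proof}

\subsection{Almost Orthogonality}

Call an operator \emph{isometric} if it is a finite real linear combination of operators $f\mapsto f\circ\gamma$, with each $\gamma$ an isometry of $M$. Every $A_t$ and every $F_t$ is isometric in this sense.

\begin{lemma}\label{lem:orth}
Let $f,f'$ be the indicators of balls of radii $0<r'\le r\le\Delta$, with arbitrary centers. Put $g=f-V(r)$ and $g'=f'-V(r')$. If $P$ and $Q$ are isometric operators, then
\[
|\ip{Pg}{Qg'}|\lesssim\norm P_0\norm Q_0\sqrt{V(r)V(r')}\,\Big(\frac{r'}r\Big)^{1/4}.
\]
\end{lemma}

\begin{proof}
Put $\theta=r'/r$ and $\rho=\sqrt{rr'}$. Let $(Kh)(x)$ be the average of $h$ over $B(x,\rho)$. All balls of radius $\rho$ have the same measure, so $K$ is self-adjoint and preserves $L^2_0(M)$. It commutes with every isometry, and hence with $P$ and $Q$. Therefore
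\begin{equation}\label{eq:split}
\ip{Pg}{Qg'}=\ip{P(g-Kg)}{Qg'}+\ip{Pg}{QKg'}.
\end{equation}

The function $g-Kg=f-Kf$ is bounded by $1$. It vanishes except where the distance to the center of the first ball is between $r-\rho$ and $r+\rho$. Since $\rho\le r$, Fact~\ref{fact:vol} gives
\[
\norm{g-Kg}_2^2\lesssim(r+\rho)^D-(r-\rho)^D\lesssim r^{D-1}\rho\lesssim V(r)\,\theta^{1/2}.
\]
The function $Kf'$ is nonnegative, has integral $V(r')$, and is at most $V(r')/V(\rho)$. Hence
\[
\norm{Kg'}_2^2\le\norm{Kf'}_2^2\le\frac{V(r')^2}{V(\rho)}\lesssim V(r')\,\theta^{D/2}\le V(r')\,\theta^{1/2}.
\]
Finally $\norm g_2^2\le V(r)$ and $\norm{g'}_2^2\le V(r')$. Apply Cauchy--Schwarz to both terms of \eqref{eq:split}.
\end{proof}

The next lemma is the form in which we use this estimate. It makes no assumption on how the radii vary.

\begin{lemma}\label{lem:variance}
For $t\ge1$, let $f_t$ be the indicator of a ball of radius $r_t\in[0,\Delta]$. Put $g_t=f_t-V(r_t)$ and $\varphi_t=q^tV(r_t)$. Let $P_t$ be isometric operators with $\norm{P_t}_0\lesssim q^{t/2}$. Then, for every finite set $I$ of indices,
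\[
\Big\|\sum_{t\in I}P_tg_t\Big\|_2^2\lesssim\sum_{t\in I}\varphi_t .
\]
\end{lemma}

\begin{proof}
We may discard the indices with $r_t=0$. For two of the remaining indices $s$ and $t$, put
\[
\theta=\frac{\min(r_s,r_t)}{\max(r_s,r_t)},\qquad
\sigma=\frac{\min(\varphi_s,\varphi_t)}{\max(\varphi_s,\varphi_t)}.
\]
The identity $q^{t-s}=(\varphi_t/\varphi_s)\cdot V(r_s)/V(r_t)$ and Fact~\ref{fact:vol} show that $\sigma\theta^D\lesssim q^{-|t-s|}$. By Lemma~\ref{lem:orth},
\[
|\ip{P_sg_s}{P_tg_t}|\lesssim\sqrt{\varphi_s\varphi_t}\,\theta^{1/4}
\le(\varphi_s+\varphi_t)\,\sigma^{1/2}\theta^{1/4}
\le(\varphi_s+\varphi_t)(\sigma\theta^D)^{1/(4D)}.
\]
The right side is $\lesssim(\varphi_s+\varphi_t)\,q^{-|t-s|/(4D)}$. Summing over $s,t\in I$ proves the lemma.
\end{proof}

\section{Proofs of the Two Main Results}

\subsection{Covering at the Volume Bound}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
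Put $g=\one_B-\mu(B)$, so that $\norm g_2\le\sqrt{\mu(B)}$ and $\norm g_1\le2\mu(B)$. By \eqref{eq:AF},
\[
A_t\one_B-m=A_tg=\sum_{0\le j\le t/2}c_jF_{t-2j}\,g,\qquad 0\le c_j\le q^j.
\]
Since $q^t\mu(B)\le m$, Lemma~\ref{lem:expand} bounds the $j$th term by $2\sqrt m$ in $L^2$ and by $4q^{-j}m$ in $L^1$. For any integer $J\ge0$, we separate the terms with $j<J$ from the others and obtain
\begin{equation}\label{eq:twonorm}
A_t\one_B-m=G_J+E_J,\qquad\norm{G_J}_2\le2J\sqrt m,\qquad\norm{E_J}_1\le8q^{-J}m .
\end{equation}

The integral in (a) equals $\norm{A_t\one_B-m}_1/m$, which is at most $2J/\sqrt m+8q^{-J}$. The choice $J=\lceil\frac12\log_qm\rceil$ proves (a).

For (b), let $U$ be the uncovered set and take $J=\lceil\log_qm\rceil$. The function $A_t\one_B$ vanishes on $U$. Integrating \eqref{eq:twonorm} over $U$ gives
\[
m\,\mu(U)\le2J\sqrt{m\,\mu(U)}+8 .
\]
Hence $\sqrt{m\,\mu(U)}\le2J+\sqrt8\le2\log_qm+5$.

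Part (c) is trivial for $t=0$. For $t\ge1$, let $U$ be the set in (c). By \eqref{eq:FA} the function $F_t\one_B$ vanishes on $U$, so
\[
(q^t+1)\mu(B)\mu(U)=-\ip{F_tg}{\one_U}\le2q^{t/2}\sqrt{\mu(B)\mu(U)}.
\]
Rearranging gives (c).
\end{proof}

\subsection{Counting Approximations}

We prove a slightly more general statement. The extra freedom is needed on $S^2$, where different words can give the same rational point.

\begin{proposition}\label{prop:count}
Let $(\Gamma,M)$ be a golden system. For $t\ge1$, let $f_t$ be the indicator of a ball of radius $r_t\in[0,\Delta]$, and let
\[
H_t=\sum_{s=0}^tb_{t,s}A_s,
\]
where the real numbers $b_{t,s}$ are bounded uniformly in $t$ and $s$. Suppose that $H_tf_t\ge0$ for all $t$. Define $h_t$ by $H_t\one=h_t\one$, and put $\Phi(T)=\sum_{t=1}^Tq^tV(r_t)$. Then, for every $\eta>0$ and almost every $x$,
\[
\sum_{t=1}^TH_tf_t(x)=\sum_{t=1}^Th_tV(r_t)+O\Big((1+\Phi(T))^{1/2}\log^{5/2+\eta}(2+\Phi(T))\Big).
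\]
\end{proposition}

\begin{proof}
After scaling we may assume that $|b_{t,s}|\le1$, so that $|h_t|\le3q^t$. Put $g_t=f_t-V(r_t)$ and $\varphi_t=q^tV(r_t)$. The error to be estimated is
\[
\mathcal E(T)=\sum_{t=1}^TH_tg_t=\sum_{t=1}^T\big(H_tf_t-h_tV(r_t)\big).
\]
If $\Phi$ is bounded, then $\sum_tH_tf_t$ is a nonnegative function with finite integral. It is finite almost everywhere, and the claim follows. So assume that $\Phi(T)\to\infty$.

\medskip\noindent\textbf{Step 1: the expansion.}
By \eqref{eq:AF} we have $A_s=\sum_{i=0}^s\kappa_iF_{s-i}$ with $0\le\kappa_i\le q^{i/2}$. Therefore $H_t=\sum_{j=0}^tc_{t,j}F_{t-j}$, where
\[
|c_{t,j}|\le\sum_{i=0}^jq^{i/2}\le4q^{j/2}.
\]
Put $u_{t,j}=c_{t,j}F_{t-j}g_t$ for $j\le t$, and $u_{t,j}=0$ for $j>t$. Then $H_tg_t=\sum_ju_{t,j}$.

By Lemma~\ref{lem:expand}, $\norm{c_{t,j}F_{t-j}}_0\le8q^{t/2}$. For each fixed $j$, Lemma~\ref{lem:variance} therefore gives
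\begin{equation}\label{eq:L2}
\Big\|\sum_{t\in I}u_{t,j}\Big\|_2^2\lesssim\sum_{t\in I}\varphi_t
\end{equation}
for all finite $I$, with a constant independent of $j$. The $L^1$ bound of Lemma~\ref{lem:expand} gives
\begin{equation}\label{eq:L1}
\norm{u_{t,j}}_1\le4q^{j/2}\cdot2q^{t-j}\cdot2V(r_t)=16\,q^{-j/2}\varphi_t .
\end{equation}

\medskip\noindent\textbf{Step 2: reduction to a grid.}
For each integer $k\ge0$, the indices $t$ with $\lceil\Phi(t)\rceil=k$ form a finite interval, possibly empty. Call it the $k$th \emph{block}. For $n\ge1$, let $\mathcal T_n$ consist of the first and last elements of the nonempty blocks with $k\le2^n$. Then $|\mathcal T_n|\le2^{n+2}$. We consider only $n$ large enough that $\mathcal T_n$ is nonempty, and put $T_n=\max\mathcal T_n$. Note that $\Phi(T_n)\le2^n$.

Suppose that $\Phi(T)\le2^n$. Let $T^-\le T\le T^+$ be the ends of the block containing $T$, so that $T^\pm\in\mathcal T_n$ and $\Phi(T^+)-\Phi(T^-)\le1$. Since $H_tf_t\ge0$, we have $H_tg_t\ge-3\varphi_t$ pointwise. It follows that
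\[
\mathcal E(T^-)-3\le\mathcal E(T)\le\mathcal E(T^+)+3 .
\]
Thus
\begin{equation}\label{eq:grid}
\max_{T:\,\Phi(T)\le2^n}|\mathcal E(T)|\le3+X_n+Z_n,
\end{equation}
where
\[
X_n=\sum_{j<2n}\ \max_{T\in\mathcal T_n}\Big|\sum_{t\le T}u_{t,j}\Big|,\qquad
Z_n=\sum_{t\le T_n}\ \sum_{j\ge2n}|u_{t,j}| .
\]

\medskip\noindent\textbf{Step 3: the two norms.}
The points of $\mathcal T_n$ cut $\{1,\dots,T_n\}$ into at most $2^{n+2}$ consecutive intervals. Fix $j$, and apply Fact~\ref{fact:max} to the sums of $u_{t,j}$ over these intervals. Its hypothesis holds by \eqref{eq:L2}. Each maximum in $X_n$ therefore has $L^2$ norm $\lesssim n2^{n/2}$, and so
\[
\norm{X_n}_2\lesssim n^22^{n/2}.
\]
By \eqref{eq:L1} and $q\ge2$,
\[
\norm{Z_n}_1\lesssim q^{-n}\Phi(T_n)\le1 .
\]
The inequalities of Chebyshev and Markov give
\[
\mu\{X_n>n^{5/2+\eta}2^{n/2}\}\lesssim n^{-1-2\eta},\qquad
\mu\{Z_n>2^{n/2}\}\lesssim2^{-n/2}.
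\]
Both bounds are summable in $n$. By Borel--Cantelli, for almost every $x$ the right side of \eqref{eq:grid} is at most $3+2n^{5/2+\eta}2^{n/2}$ for all large $n$. Given a large $T$, use the $n$ with $2^{n-1}<\Phi(T)\le2^n$. The finitely many remaining $T$ affect only the implied constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $f_t$ be the indicator of $B(y_t,\psi(t))$, and take $H_t=|\Gamma_0|A_t$. Then $H_tf_t(x)$ is the number of $\gamma\in\Gamma_t$ with $d(x,\gamma y_t)<\psi(t)$, and $h_t=|\Gamma_t|$. Since $\Psi(T)=|\Gamma_0|(1+1/q)\Phi(T)$, the theorem follows from Proposition~\ref{prop:count}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:khintchine}]
By Fact~\ref{fact:vol}, $\Psi(T)$ is bounded exactly when $\sum_tq^t\psi(t)^D$ converges. Theorem~\ref{thm:count} with $y_t=y$ shows that $N(x,T)$ is almost surely bounded in that case, and almost surely unbounded otherwise. This is the first claim.

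If $\sum_tq^t\psi(t)^s$ converges, then the balls $B(\gamma y,\psi(|\gamma|))$ with $|\gamma|\ge T$ cover $W(\psi)$, and the sum of the $s$th powers of their radii tends to $0$ with $T$. So the Hausdorff measure is $0$. If the series diverges, then the first claim shows that $W(\min(\psi^{s/D},\Delta))$ has full measure. Theorem~\ref{thm:mtp}, applied to the balls of positive radius, completes the proof.
\end{proof}

\section{Applications to Spheres and Gate Counts}

\subsection{Rational Points on Spheres}

We identify $S^3$ with the unit quaternions and $S^2$ with the pure unit quaternions. For a quaternion $\alpha$ put $\alpha'=\bi\alpha\bi^{-1}$, so that $\bi\alpha=\alpha'\bi$. This operation changes the signs of the $\bj$ and $\bk$ coordinates. It permutes $S_p$ and commutes with conjugation. It fixes exactly two letters, namely $s_0=a+b\bi$ and $\bar s_0$, where $p=a^2+b^2$ with $a,b>0$ and $a$ odd.

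Let $\mathcal W_k$ be the set of reduced words of length $k$ that do not end in $s_0$ or $\bar s_0$. It consists of the empty word for $k=0$, and it has $(p-1)p^{k-1}$ elements for $k\ge1$.

\begin{lemma}\label{lem:param}
For $k\ge1$, the map $(\epsilon,\alpha)\mapsto\epsilon\,\alpha\bi\bar\alpha$ is a bijection from $\{\pm1\}\times\mathcal W_k$ onto the set of primitive pure integer quaternions $v\equiv\bi\pmod2$ of norm $p^{2k}$.
\end{lemma}

\begin{proof}
Let $\alpha=\ell_1\cdots\ell_k$ be a reduced word. Then $\alpha\bi\bar\alpha$ is pure and equals $w\bi$, where
\[
w=\ell_1\cdots\ell_k\,\bar\ell_k'\cdots\bar\ell_1'.
\]
The word $w$ is reduced exactly when $\ell_k'\ne\ell_k$, that is, when $\alpha\in\mathcal W_k$. In that case $w$ is primitive and $w\equiv1\pmod2$, so the map takes values in the stated set. By Theorem~\ref{thm:factor}, $\epsilon w$ determines $\epsilon$ and the letters of $w$. Hence the map is injective.

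Conversely, let $v$ be in the stated set. Theorem~\ref{thm:factor} applied to $v\bi^{-1}$ gives $v=\epsilon w\bi$ with $w=\ell_1\cdots\ell_{2k}$ reduced. Then $\bar v=-\epsilon\,\bi\bar w=-\epsilon\,\bar w'\bi$. Since $v$ is pure, $\bar v=-v$, and so $\bar w'=w$. Uniqueness of the factorization gives $\ell_{2k+1-i}=\bar\ell_i'$ for all $i$. Thus $v=\epsilon\,\alpha\bi\bar\alpha$ with $\alpha=\ell_1\cdots\ell_k$, and $\alpha\in\mathcal W_k$ because $w$ is reduced.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spheres}]
Since $p^{2k}\equiv1\pmod4$, an integer vector in $\Z^3$ or $\Z^4$ of length $p^k$ has exactly one odd coordinate.

\medskip\noindent\textbf{The case $D=2$.}
Fix $\epsilon\in\{\pm1\}$ and a radius $r$. Let $f$ be the indicator of $B(\epsilon\bi,r)$, and put
\[
n_k(x)=\#\{\alpha\in\mathcal W_k:d(x,\epsilon\,\alpha\bi\alpha^{-1})<r\}.
\]
Every reduced word of length $t$ either lies in $\mathcal W_t$, or is uniquely a word of $\mathcal W_k$, for some $k<t$, followed by $s_0^{t-k}$ or $\bar s_0^{\,t-k}$. Both $s_0$ and $\bar s_0$ commute with $\bi$. In the system $(\Gamma^{(p)},S^2)$ we therefore have $A_tf=n_t+2\sum_{k<t}n_k$. Inverting the power series $(1+u)/(1-u)$ gives
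\[
n_t=H_tf,\qquad\text{where}\quad H_t=A_t+2\sum_{j=1}^t(-1)^jA_{t-j}.
\]
This holds for every $r$. Taking $r>\pi$ shows that $H_t\one=|\mathcal W_t|\one$.

Now apply Proposition~\ref{prop:count} with $f_t$ the indicator of $B(\epsilon\bi,\psi(t))$. The coefficients of $H_t$ are bounded by $2$, and $H_tf_t\ge0$ because it is a count. By Lemma~\ref{lem:param}, the two choices of $\epsilon$ together count each primitive $v\equiv\bi\pmod2$ exactly once.

The cyclic permutation of $\bi,\bj,\bk$ is an isometry of $S^2$ that permutes the primitive vectors of each length. So the same formula holds for the classes $v\equiv\bj$ and $v\equiv\bk$. Adding the six formulas gives the main term with $R_2(k)=6|\mathcal W_k|$.

\medskip\noindent\textbf{The case $D=3$.}
By Theorem~\ref{thm:factor}, every primitive integer quaternion of norm $p^{2k}$ is uniquely $\pm wu$, where $w$ is a reduced word of length $2k$ and $u\in\{1,\bi,\bj,\bk\}$. We use the golden system $\Gamma^{(p)}$ acting by left multiplication on $M=S^3/\{\pm1\}\cong SO(3)$.

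Let $r\le\pi/2$. A point of $M$ is within distance $r$ of the class of $x$ exactly when one of its two lifts is within distance $r$ of $x$, and both lifts cannot be. A ball of radius $r$ in $M$ has twice the normalized measure of the corresponding ball in $S^3$.

For each of the four choices of $u$, apply Theorem~\ref{thm:count} with center $u$, with radius $\psi(k)$ at length $2k$, and with radius $0$ at odd lengths. The sum of the four formulas has main term
\[
\sum_{k\le K}4\cdot(p+1)p^{2k-1}\cdot2V(\psi(k)),
\]
where $V$ refers to $S^3$. This is $\Psi(K)$.

\medskip
In both cases $R_D(k)V(\psi(k))$ is comparable to $p^{(D-1)k}\psi(k)^D$, which gives the last statement.
\end{proof}

\subsection{Gate Counts}

\begin{proof}[Proof of Corollary~\ref{cor:gates}]
Let $t\ge0$ be an integer. The volume bound and Theorem~\ref{thm:cover}(c) give
\[
\mu\{\tau_\varepsilon\le t\}\le3|\Gamma_0|\,q^{t-t_\varepsilon},\qquad
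\mu\{\tau_\varepsilon>t\}\le4q^{t_\varepsilon-t}.
\]
Use the first bound with $t=\lfloor t_\varepsilon-s\rfloor$, if this is nonnegative, and the second with $t=\lfloor t_\varepsilon+s\rfloor$. This proves the tail bound, and hence $\int\tau_\varepsilon\,d\mu=t_\varepsilon+O(1)$. The claims about Clifford+$T$ follow from Theorem~\ref{thm:clifford}, with $M=PU(2)$ and with $M$ the Bloch sphere $S^2$.

For the $\limsup$, choose $\varepsilon_k$ with $V(\varepsilon_k)=q^{-k}$, and fix $a>1$. By the tail bound and Borel--Cantelli, almost every $x$ satisfies $\tau_{\varepsilon_k}(x)\le k+a\log_qk$ for all large $k$. Both $\tau_\varepsilon(x)$ and $t_\varepsilon$ are monotone in $\varepsilon$, so the $\limsup$ is at most $a$.

For the $\liminf$, let $a\ge1$, and choose $\psi_a$ with $V(\psi_a(t))=q^{-t}t^{-a}$ for $t\ge1$. By Corollary~\ref{cor:khintchine}, almost every $x$ lies in $W(\psi_1)$. For such $x$ there are infinitely many $t$ for which $\varepsilon=\psi_1(t)$ satisfies $\tau_\varepsilon(x)\le t=t_\varepsilon-\log_qt$. So the $\liminf$ is at most $-1$.

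Now let $a>1$. Almost every $x$ lies outside both $W(\psi_a)$ and the countable set $\Gamma y$. For such $x$, the number $t=\tau_\varepsilon(x)$ tends to infinity as $\varepsilon\to0$. For small $\varepsilon$ we must therefore have $\varepsilon>\psi_a(t)$, which gives $t_\varepsilon\le t+a\log_qt$. Hence either $t\ge t_\varepsilon$ or $t\ge t_\varepsilon-a\log_qt_\varepsilon$, and the $\liminf$ is at least $-a$. Letting $a\downarrow1$ along a sequence finishes both arguments.
\end{proof}

\appendix

\section{Proofs of the Standard Facts}\label{app}

\begin{proof}[Proof of Fact~\ref{fact:hecke}]
Each $\Gamma_t$ is closed under inversion, and under multiplication by $\Gamma_0$ on either side. This gives the first sentence. For $t\ge1$,
\[
A_1A_tf(x)=\frac1{|\Gamma_0|^2}\sum_{\sigma\in\Gamma_1}\sum_{\gamma\in\Gamma_t}f\big((\sigma\gamma)^{-1}x\big).
\]
For a given $\delta\in\Gamma$, the number of pairs with $\sigma\gamma=\delta$ is $|\Gamma_0|$ times the number of neighbors of $o$ at distance $t$ from $\delta o$. The latter number is $1$ if $|\delta|=t+1$, is $q$ if $|\delta|=t-1\ge1$, and is $q+1$ if $|\delta|=0$ and $t=1$. It is $0$ in all other cases.
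\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:vol}]
Fix $x\in M$. Every point at distance $r$ from $x$ is the image under $\exp_x$ of a tangent vector of length $r\le\Delta$. The Jacobian of $\exp_x$ is bounded on the closed ball of radius $\Delta$. This gives $V(b)-V(a)\lesssim b^D-a^D$, and shows that distance spheres are null. Hence $V$ is continuous and $V(\Delta)=1$. The function $V(r)/r^D$ is continuous and positive on $(0,\Delta]$ and has a positive limit at $0$, so it is bounded above and below.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:max}]
Add zero terms so that $L=2^\ell$. Every initial segment of $\{1,\dots,L\}$ is a disjoint union of at most $\ell+1$ dyadic intervals. By Cauchy--Schwarz,
\[
\max_{k\le L}\Big|\sum_{i\le k}Y_i\Big|^2\le(\ell+1)\sum_{I\text{ dyadic}}\Big|\sum_{i\in I}Y_i\Big|^2
\]
pointwise. Now integrate, and use that each index lies in exactly $\ell+1$ dyadic intervals.
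\end{proof}

\end{document}
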